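\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cL{\mathcal{L}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\sA{\mathsf{A}}
\def\sB{\mathsf{B}}
\def\bk{\mathbf{k}}
\def\one{\mathbf{1}}
\def\vphi{\varphi}
\def\eps{\varepsilon}
\def\pa{\partial}
\def\hu{\widehat u}
\def\Re{\mathrm{Re}\,}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rkex}[theorem]{Remarks \& Examples}

\title{Golden ratio superdiffusion for coupled stochastic Burgers equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the large scale behavior of one-dimensional systems with several conservation laws. For a single conserved field with a quadratic current, the dynamic exponent is $3/2$. When two fields travel at different speeds, and the current of each contains the square of the other but not its own square, mode coupling theory predicts that the dynamic exponent is the golden ratio $\vphi=(1+\sqrt5)/2$. We prove this prediction for coupled stochastic Burgers equations, on the lattice and uniformly in a spectral cutoff, at any fixed strength of the nonlinearity. A mode of wave number $k$ relaxes on the time scale $|k|^{-\vphi+o(1)}$, and the variance of the integrated current grows like $t^{3-\vphi+o(1)}$.
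\end{abstract}

\tableofcontents

\section{Introduction}

Nonlinear fluctuating hydrodynamics \cite{vB,Sp} describes the equilibrium fluctuations of a one-dimensional system with $n$ conservation laws by the equations
\begin{equation}\label{eq:SBE}
\pa_t u_\alpha+\pa_x\Big(c_\alpha u_\alpha+\sum_{\beta,\gamma}G_{\alpha\beta\gamma}u_\beta u_\gamma\Big)
=\big(D\,\pa_x^2u+\sqrt{2D}\,\pa_x\dot W\big)_\alpha ,\qquad 1\le\alpha\le n .
\end{equation}
The $u_\alpha(t,x)$ are the normal modes, the $c_\alpha$ are their velocities, $D$ is a positive definite matrix and $\dot W$ is a space-time white noise. It is the standard framework for anomalous transport in oscillator chains and driven lattice gases (see \cite{LLP} for a recent review). We take the tensor $G$ fully symmetric, so that spatial white noise is invariant \cite{FH,GP}. The main observable is the stationary correlation
\begin{equation}\label{eq:S}
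S_\alpha(k,t)=\EE\big[\hu_\alpha(t,k)\,\overline{\hu_\alpha(0,k)}\big],\qquad S_\alpha(k,0)=1 .
\end{equation}
The mode $\alpha$ has \emph{dynamic exponent} $z_\alpha$ if $e^{ic_\alpha kt}S_\alpha(k,t)$ decays on the time scale $|k|^{-z_\alpha}$ as $k\to0$.

When the velocities are distinct, the expected exponents depend only on which coefficients $G_{\alpha\beta\beta}$ vanish. A self-coupling $G_{\alpha\alpha\alpha}\ne0$ gives the Kardar--Parisi--Zhang (KPZ) value $3/2$. In its absence, a coupling $G_{\alpha\beta\beta}\ne0$ to a single other mode should give
\begin{equation}\label{eq:rule}
z_\alpha=1+\frac1{z_\beta}.
\end{equation}
For two modes which drive each other in this way, Spohn and Stoltz \cite{SS} and Popkov, Schmidt and Sch\"utz \cite{PSS} were led to conjecture that
$$
z_1=z_2=\vphi:=\frac{1+\sqrt5}{2}.
$$
This is the limit point of the Fibonacci family of universality classes of \cite{PSSS}; see also \cite{PS}. The conjecture rests on a one-loop closure, a scaling ansatz and simulations.

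\smallskip

The rigorous results on superdiffusive exponents for such systems rely on special structures. For $n=1$ the exponent $3/2$ was obtained in \cite{BQS} by approximation with the exclusion process. For harmonic chains with conservative noise, the second moments solve closed equations, and the energy follows a fractional heat equation of order $3/2$ \cite{JKO,BGJ,KO}. This is (\ref{eq:rule}) with $z_\beta=2$. For weak nonlinearities, coupled Burgers equations have been derived from particle systems \cite{BFS}.

Without such structures, the main tool is the resolvent method of Landim, Quastel, Salmhofer and Yau \cite{LQSY}. In two dimensions it identifies the logarithmic corrections to diffusion \cite{Y,CET,CMT}. In one dimension it has given bounds that do not match: the variance of the integrated current lies between $t^{5/4}$ and $t^{3/2}$ in the sense of Laplace transforms \cite{LQSY,SaS,BG}. To our knowledge, the golden ratio has not been established for any model, nor for the one-loop equations themselves.

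\smallskip

To state a first result, we use the nearest neighbor discretization of (\ref{eq:SBE}) due to Sasamoto and Spohn \cite{SaS,Sp}. For $x\in\ZZ/L\ZZ$, the vector $u_x\in\RR^n$ solves
\begin{equation}\label{eq:lattice}
du_x=\Big[D\Delta u_x-\frac c2(u_{x+1}-u_{x-1})-(w_x-w_{x-1})\Big]dt+\sqrt{2D}\,(dW_x-dW_{x-1}).
\end{equation}
Here $c=\mathrm{diag}(c_\alpha)$, $\Delta$ is the discrete Laplacian, the $W_x$ are independent Brownian motions in $\RR^n$, and
$$
w_x^\alpha=\frac13\sum_{\beta,\gamma}G_{\alpha\beta\gamma}\big(u_x^\beta u_x^\gamma+u_x^\beta u_{x+1}^\gamma+u_{x+1}^\beta u_{x+1}^\gamma\big).
$$
We start from the standard Gaussian measure, which is invariant, and set $\hu_\alpha(k)=L^{-1/2}\sum_xe^{-ikx}u_x^\alpha$ for $k\in\frac{2\pi}L\ZZ$.

\begin{theorem}\label{thm:0}
Let $n=2$, $c_1\ne c_2$, $G_{111}=G_{222}=0$ and $G_{122}\,G_{211}\ne0$. For every $\eps\in(0,1/2)$ there is a constant $C$, independent of $L$, such that for $\alpha=1,2$ and all wave numbers $L^{-1/5}\le|k|\le1/2$,
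\begin{align}
\big|e^{ic_\alpha kt}S_\alpha(k,t)-1\big|&\le C|k|^{\eps/4}&&\text{for all }0\le t\le|k|^{-\vphi+\eps},\label{eq:before}\\
\frac1T\int_0^T|S_\alpha(k,t)|^2\,dt&\le C|k|^{\eps/2}&&\text{for all }T\ge|k|^{-\vphi-\eps}.\label{eq:after}
\end{align}
\end{theorem}

Thus both dynamic exponents equal $\vphi$. No smallness of $G$ is required. The physics literature also predicts that the rescaled correlation converges to an asymmetric $\vphi$-stable law. We prove the exponent only, and do not identify the scaling function.

\smallskip

The idea of the proof has a parallel in kinetic theory. Mellet, Mischler and Mouhot \cite{MMM} derive fractional diffusion from a linear Boltzmann equation by eliminating the velocity in Laplace--Fourier variables. What remains is a scalar symbol, and its order is decided at the scale where transport balances the collision frequency (see \cite{BMP} for collision frequencies vanishing at a point). Here the velocity variable is replaced by the wave number of a pair of modes. The collision frequency is no longer given: it is the symbol itself, at a much larger wave number. We show that the estimate of this symbol, viewed as a map on upper and lower bounds for the exponent, is a contraction.

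To apply this to the nonlinear dynamics, we use the chaos expansion and the variational bounds of the resolvent method \cite{LQSY,KLO}, in the Fourier form of \cite{GP,CET}. The usual monotone truncation of the resolvent is not available, because transport acts inside each chaos. We replace it by a family of seminorms in which transport can be used to cancel the nonlinearity.

\smallskip

Section \ref{sec:simple} explains the contraction on a single integral. Section \ref{sec:results} states the results for $n$ modes: Theorem \ref{thm:1}, which contains Theorem \ref{thm:0}, and Theorem \ref{thm:2} on the current. They are proved in Sections \ref{sec:proof1} and \ref{sec:proof2}. The appendix collects standard facts about the dynamics.

\section{The symbol in the simplest scenario}\label{sec:simple}

This section is motivation, and the later proofs do not depend on it. Steps 1 and 3 are informal.

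\medskip\noindent{\bf Step 1: Elimination of the pairs.}
The mode $\hu_1(k)$ is driven by the products $k\,\hu_2(p)\hu_2(k-p)$. In the frame of the first mode, such a product oscillates at the frequency $(c_2-c_1)k$. Suppose that it also relaxes at a given rate $\nu(p)$. We can then solve for it in Laplace variables and substitute in the equation for $\hu_1(k)$. Up to constants, the resulting damping rate is
$$
d(k)=\int_{-1}^1\frac{k^2\,\nu(p)}{\nu(p)^2+k^2}\,dp .
$$
This is the integral which produces the fractional Laplacian in \cite{MMM}. For $\nu(p)=|p|^z$ with $z>1$, the change of variables $p=|k|^{1/z}w$ gives $d(k)\sim C|k|^{1+1/z}$, which is (\ref{eq:rule}).

\medskip\noindent{\bf Step 2: The contraction.}
Rough information on $\nu$ gives better information on $d$.

\begin{proposition}
Let $0\le\theta\le1/\vphi$ and $|p|^{\vphi+\theta}\le\nu(p)\le|p|^{\vphi-\theta}$ for $|p|\le 1$. Then for $0<|k|\le1$,
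$$C^{-1}|k|^{\vphi+\theta/\vphi}\le d(k)\le C|k|^{\vphi-\theta/\vphi}.$$
\end{proposition}

\begin{proof}
Let $P=|k|^{1/\vphi}$, so that $|k|P=|k|^\vphi$. The integrand is at most $\nu(p)$, which we use for $|p|\le P$, and at most $k^2/\nu(p)$, which we use for $|p|>P$. Both regions contribute $O(|k|P^{1-\theta})$. For $P/2\le|p|\le P$ the integrand is at least $C^{-1}|k|P^\theta$.
\end{proof}

\noindent{\bf Step 3: What remains to be done.}
In the true dynamics a pair has no given relaxation rate. It is coupled to triples, then to quadruples, and so on, and the factors of a product can recombine in a different order. We therefore need a version of Step 2 for products of any degree. The recombinations will be harmless because the wave numbers jump from $|k|$ to $P\gg|k|$ at each stage.

\section{Results for general systems}\label{sec:results}

We treat two regularizations of (\ref{eq:SBE}) together. In both, the state is a finite family $\hu_\alpha(k)=\overline{\hu_\alpha(-k)}$, $k\in\Lambda$, and the generator is $\cL=\cL_0+\cA$. The Ornstein--Uhlenbeck operator $\cL_0$ is symmetric for the standard Gaussian measure, with $\cL_0\hu(k)=-\nu_0(k)D\hu(k)$. The vector field $\cA$ is defined by
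\begin{equation}\label{eq:A}
\cA\hu_\alpha(k)=-ic_\alpha s(k)\hu_\alpha(k)-\frac{i}{\sqrt L}\sum_{\beta,\gamma}\sum_{p+p'=k}G_{\alpha\beta\gamma}V(p,p')\,\hu_\beta(p)\hu_\gamma(p').
\end{equation}

\medskip\noindent{\bf Assumption (A1)} {\it The model is one of the following.
\begin{itemize}
\item The lattice system (\ref{eq:lattice}). Then $\Lambda=\frac{2\pi}L\ZZ/2\pi\ZZ$, $|k|$ is the distance to $2\pi\ZZ$, and
$$\nu_0(k)=4\sin^2\tfrac k2,\quad s(k)=\sin k,\quad V(p,p')=\tfrac13\big(2\sin(p+p')+\sin p+\sin p'\big).$$
\item The Galerkin truncation of (\ref{eq:SBE}) on $\RR/L\ZZ$ with cutoff $N\ge1$. Then $\Lambda=\frac{2\pi}L\ZZ\cap[-N,N]$, $\nu_0(k)=k^2$, $s(k)=k$ and $V(p,p')=p+p'$.
\end{itemize}}

\noindent{\bf Assumption (A2)} {\it The real tensor $G$ is fully symmetric, $D$ is symmetric positive definite, and the initial law is the standard Gaussian measure.}

\medskip\noindent{\bf Assumption (B1)} {\it The velocities $c_1,\dots,c_n$ are distinct.}

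\medskip\noindent{\bf Assumption (B2)} {\it The matrix $\Gamma_{\alpha\beta}=G_{\alpha\beta\beta}$ has zero diagonal and is invertible.}

\begin{rkex}
(i) For $n=2$, (B2) is exactly the condition on $G$ in Theorem \ref{thm:0}, which is the condition for two golden modes in \cite{SS,PSS}. For larger $n$ it holds for generic tensors without self-coupling. It also holds for the cyclic couplings, where $\Gamma_{\alpha\beta}\neq0$ exactly when $\beta=\alpha+1$ modulo $n$.

(ii) In both models $\nu_0(k)$ is comparable to $|k|^2$, $s$ is odd, and
\begin{equation}\label{eq:sym1}
|s(p)+s(p')|\le|p+p'|,\qquad |V(p,p')|\le|p+p'| .
\end{equation}
Moreover, for small $p,p'$,
\begin{equation}\label{eq:sym2}
s'(p)=1+O(p^2),\qquad s(p)+s(p'),\ V(p,p')=(p+p')\big(1+O(p^2+p'^2)\big).
\end{equation}
\end{rkex}

\begin{theorem}[Dynamic exponent]\label{thm:1}
Assume (A1-A2) and (B1-B2). For every $\eps\in(0,1/2)$ there is a constant $C=C(\eps,c,G,D)$ such that (\ref{eq:before}) and (\ref{eq:after}) hold for every $\alpha$ and every $k\in\Lambda$ with $L^{-1/5}\le|k|\le1/2$.
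\end{theorem}

The second result concerns the centered nonlinear part of the total current. On the lattice it is $J_\alpha=L^{-1/2}\sum_x(w_x^\alpha-\EE w_x^\alpha)$. In Fourier variables, with colons denoting Wick products,
\begin{equation}\label{eq:J}
J_\alpha=L^{-1/2}\sum_{\beta,\gamma}\sum_{p\in\Lambda}G_{\alpha\beta\gamma}\,v(p):\!\hu_\beta(p)\hu_\gamma(-p)\!:\,,
\end{equation}
where $v(p)=(2+\cos p)/3$. For the Galerkin model we use (\ref{eq:J}) with $v=1$.

\begin{theorem}[Growth of the current variance]\label{thm:2}
Assume (A1-A2) and (B1-B2). For every $\eps>0$ there is $t_0=t_0(\eps,c,G,D)$ such that for every $\alpha$ and all $t_0\le t\le L^{1/3}$,
$$
t^{3-\vphi-\eps}\le\EE\Big(\int_0^tJ_\alpha(u(t'))\,dt'\Big)^2\le t^{3-\vphi+\eps}.
$$
\end{theorem}

The Green--Kubo diffusivity therefore diverges like $t^{2-\vphi+o(1)}$, with $2-\vphi=0.381\ldots$ No constant depends on $L$ or $N$, so the bounds pass to any limit of these quantities in infinite volume or without cutoff.

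\section{Proof of Theorem \ref{thm:1}}\label{sec:proof1}

Until the end of Section \ref{sec:upper} we fix a Laplace variable $\lambda$, a total wave number $K\in\Lambda$ and a real frequency $\omega$, with
\begin{equation}\label{eq:standing}
0<\lambda\le\tfrac12,\qquad L\ge\lambda^{-2},\qquad|\omega|\le c_*|K|,\qquad c_*:=1+\max_\alpha|c_\alpha| .
\end{equation}
We write $A\lesssim B$ for $A\le CB$, and $A\lessapprox B$ for $A\le C|\log\lambda|^CB$. The constant $C$ may depend on $c,G,D$ and on the parameters $m,\theta$ below. It never depends on $\lambda,K,\omega,L,N$.

We write $\int dp$ for $L^{-1}\sum_{p\in\Lambda}$. An interval of length $r\ge\lambda^2$ then has measure $\lesssim r$.

\subsection{A priori estimates}

Let $\langle\cdot,\cdot\rangle$ be the scalar product of the complex Gaussian space $L^2$, antilinear in the first argument. Set
$$
\sB=\lambda-\cL_0,\qquad\sA=\cA+i\omega,\qquad\|f\|_\pm^2=\langle f,\sB^{\pm1}f\rangle .
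$$
The operator $\sA$ is skew-symmetric on polynomials. For a polynomial $f$, let $\mu_f$ be its spectral measure, defined by $\EE[f(u(t))\overline{f(u(0))}]=\int e^{-i\tau t}\mu_f(d\tau)$. We shall estimate
\begin{equation}\label{eq:Q}
Q_f(\lambda,\omega):=\Re\langle f,(\lambda-i\omega-\cL)^{-1}f\rangle=\int\frac{\lambda}{\lambda^2+(\tau-\omega)^2}\,\mu_f(d\tau).
\end{equation}
The following bounds are a form of the classical variational principles for non-reversible generators \cite{KLO}.

\begin{lemma}\label{lem:var}
For all polynomials $f$ and $g\neq 0$,
$$
\frac{(\Re\langle g,f\rangle)^2}{\|g\|_+^2+\|\sA g\|_-^2}\le Q_f(\lambda,\omega)\le3\big(\|g\|_+^2+\|f+\sA g\|_-^2\big).
$$
The upper bound also holds for $g=0$.
\end{lemma}

\begin{proof}
Let $\psi=(\lambda-i\omega-\cL)^{-1}f$ and $Q=Q_f(\lambda,\omega)$. By Lemma \ref{lem:app},
$$
\|\psi\|_+^2\le Q,\qquad\langle(\sB+\sA)g,\psi\rangle=\langle g,f\rangle .
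$$
Since $\Re\langle g,\sA g\rangle=0$, we have $\|(\sB+\sA)g\|_-^2=\|g\|_+^2+\|\sA g\|_-^2$. The lower bound follows by Cauchy--Schwarz. With $r=f+\sA g$, the same identities give
$$
Q=\Re\big(\langle r,\psi\rangle+\langle\sB g,\psi\rangle-\langle g,r\rangle\big)\le(\|r\|_-+\|g\|_+)\sqrt Q+\|g\|_+\|r\|_- ,
$$
which implies the upper bound.
\end{proof}

\subsection{Another formulation of the resolvent bounds}

A \emph{leg} is a pair $\xi=(\alpha,k)$ made of a type and a wave number. A \emph{kernel of degree $m\geq 1$} is a function $h(\xi_1,\dots,\xi_m)$ on the set $k_1+\dots+k_m=K$. It need not be symmetric. We write $\int h$ for $L^{-(m-1)}$ times the sum of $h$ over this set, and we define
$$
X_h=L^{-(m-1)/2}\sum h(\xi_1,\dots,\xi_m):\!\hu(\xi_1)\cdots\hu(\xi_m)\!:\,.
$$
Permuting the arguments of $h$ does not change $X_h$. The $X_h$ of degree $m$ form a space $\cH_m$, and these spaces are mutually orthogonal. For symmetric kernels, $\langle X_h,X_g\rangle=m!\int\bar hg$. On configurations of any degree we define
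$$
|\bk|=\max_i|k_i|,\qquad\Omega=\sum_ic_{\alpha_i}s(k_i)-\omega .
$$
By (\ref{eq:standing}) we always have $|\Omega|\lesssim|\bk|$. On $\cH_m$ the operator $\sB$ is comparable to multiplication of the kernel by $\lambda+|\bk|^2$. Hence
\begin{equation}\label{eq:pm}
\|X_h\|_\pm^2\lesssim\int(\lambda+|\bk|^2)^{\pm1}|h|^2 .
\end{equation}

By the product formula for Wick polynomials, the quadratic part of $\cA$ changes the degree by $+1$, $-1$ or $-3$. Skew-symmetry rules out the last case, and shows that the second is minus the adjoint of the first. Thus
$$
\sA=\sA_++\sA_0+\sA_-,\qquad\sA_0X_h=X_{-i\Omega h},\qquad\sA_-=-\sA_+^* .
$$
The operator $\sA_+$ splits one leg in two. More precisely, $\sA_+X_h$ is a sum, over the legs of $h$ and over the types $\alpha,\beta,\gamma$, of terms $X_y$. After relabeling, $y$ is supported where its first two legs have types $\beta,\gamma$, and
\begin{equation}\label{eq:split}
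y\big((\beta,p),(\gamma,q-p),\dots\big)=-iG_{\alpha\beta\gamma}V(p,q-p)\,h\big((\alpha,q),\dots\big).
\end{equation}
The operator $\sA_-$ merges two legs: $\sA_-X_g=\sum_{i<j}X_{M_{ij}g}$, where $M_{ij}$ acts on the legs $i,j$ as $M=M_{12}$ acts on the first two,
\begin{equation}\label{eq:merge}
Mg\big((\alpha,q),\dots\big)=-2i\sum_{\beta,\gamma}G_{\alpha\beta\gamma}\int V(p,q-p)\,g\big((\beta,p),(\gamma,q-p),\dots\big)\,dp .
\end{equation}
Finally, $\sA_-=0$ on $\cH_1$.

We record two elementary estimates. First, for $y$ as in (\ref{eq:split}), the bounds (\ref{eq:sym1}) and (\ref{eq:pm}) give
\begin{equation}\label{eq:bare}
\|X_y\|_-^2\lesssim\int|h|^2\int\frac{|q|^2\,dp}{\lambda+|q|^2+|p|^2}\lesssim\int\min\Big(|q|,\frac{|q|^2}{\sqrt\lambda}\Big)|h|^2 .
\end{equation}
Second, suppose that $g$ is supported where $|k_j|\le\kappa$, with $\kappa\ge\lambda$. Then
\begin{equation}\label{eq:off}
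\|X_{M_{ij}g}\|_-^2\lesssim\kappa\int|g|^2 .
\end{equation}
Indeed, the integral in (\ref{eq:merge}) then runs over a set of measure $\lesssim\kappa$, so Cauchy--Schwarz applies. The factor $|V|^2\le|q|^2$ is absorbed by the weight in (\ref{eq:pm}).

\smallskip

We now introduce the quantities on which we argue by induction. For a polynomial $Y$, let
$$
\cN_m(Y)=\inf\Big\{\big(\|g\|_+^2+\|Y+\sA g\|_-^2\big)^{1/2}\ ;\ g\in\bigoplus_{j>m}\cH_j\Big\},
$$
where only finite sums are allowed. This is the cost of removing $Y$ with correctors of degree larger than $m$. Each $\cN_m$ is a seminorm, and the definition gives
\begin{equation}\label{eq:rules}
\cN_m(Y)\le\cN_{m+1}(Y)\le\|Y\|_-,\qquad\cN_m(\sA g)\le\|g\|_+\quad\text{for }g\in\cH_{m+1}.
\end{equation}
Let $f,X\in\cH_m$, with $X\neq0$ and $\sA_0X=\sA_-X=0$. We apply the lower bound of Lemma \ref{lem:var} to $X+g$ and the upper bound to $g$, and optimize over the correctors $g$. We obtain
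\begin{equation}\label{eq:QN}
\frac{(\Re\langle X,f\rangle)^2}{\|X\|_+^2+\cN_m(\sA_+X)^2}\le Q_f(\lambda,\omega)\le3\,\cN_m(f)^2 .
\end{equation}
Both sides of (\ref{eq:QN}) require only \emph{upper} bounds on $\cN_m$. They are provided by the next proposition, in terms of the weights
$$
a_\theta=\lambda^{3/2}+|\Omega|+|\bk|^{\vphi-\theta}+|\bk|^2,\qquad
b_\theta=\lambda+|\bk|^2+\min(1,|\bk|)^{\vphi+\theta}.
$$
These are an upper and a lower bound for the damping rate of a product of modes.

\begin{proposition}\label{prop:main}
Let $\theta=\vphi^{-j}$ with $j\ge1$ an integer. For every $m\ge1$ and all kernels $F,h$ of degree $m$,
\begin{align}
\cN_m(X_F)^2&\lessapprox\int\frac{|F|^2}{b_\theta},\tag{$\mathrm I_\theta$}\\
\cN_m(\sA_+X_h)^2&\lessapprox\int a_\theta\,|h|^2.\tag{$\mathrm{II}_\theta$}
\end{align}
\end{proposition}

For $j=1$ we have $\vphi+\theta=\sqrt5>2$ and $\vphi-\theta=1$. The proposition then follows from (\ref{eq:rules}), (\ref{eq:pm}) and (\ref{eq:bare}). From now on we assume $(\mathrm I_\theta)$ and $(\mathrm{II}_\theta)$ for all $m$, with $\theta\le1/\vphi$. We shall prove both for
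$$\theta'=\theta/\vphi .$$

We first localize. Let $\kappa_0$ be a small dyadic number, depending only on $c$. On the regions $|\bk|\le\lambda$ and $|\bk|>\kappa_0$, both estimates follow again from (\ref{eq:pm}) and (\ref{eq:bare}). The remaining region is covered by $O(|\log\lambda|)$ dyadic blocks. By the triangle inequality, at the price of a factor $|\log\lambda|$, we may assume that $F$ and $h$ are supported in one block
\begin{equation}\label{eq:block}
\kappa/2<|\bk|\le\kappa,\qquad\lambda\le\kappa\le\kappa_0 .
\end{equation}
As in Section \ref{sec:simple}, transport and relaxation balance at the scale
\begin{equation}\label{eq:P}
P=\kappa^{1/\vphi},\qquad\text{for which}\qquad P^\vphi=\kappa,\quad\kappa P=\kappa^\vphi,\quad P^\theta=\kappa^{\theta'} .
\end{equation}
The next lemma allows us to trade a merged kernel for a transported one, in either direction.

\begin{lemma}\label{lem:trade}
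Let $g$ be a kernel of degree $m+1$, supported where $|\bk|\le1$ and $|k_j|\le\kappa$ for all $j\ge3$. Then
$$
\cN_m(X_{Mg}+\sA_0X_g)^2\lessapprox\int\big(\kappa+|\Omega|+|\bk|^{\vphi-\theta}\big)|g|^2 .
$$
\end{lemma}

\begin{proof}
We have
$$
X_{Mg}+\sA_0X_g=\sA X_g-\sA_+X_g-\sum_{i<j,\ j\ge3}X_{M_{ij}g}.
$$
By (\ref{eq:rules}), the seminorm $\cN_m$ of the left side is at most
$$
\|X_g\|_++\cN_{m+1}(\sA_+X_g)+\sum_{i<j,\ j\ge3}\|X_{M_{ij}g}\|_- .
$$
We bound these terms by (\ref{eq:pm}), $(\mathrm{II}_\theta)$ and (\ref{eq:off}) respectively, using $\lambda\le\kappa$.
\end{proof}

\subsection{Lower bound on the symbol}

\begin{lemma}\label{lem:I}
The estimate $(\mathrm I_{\theta'})$ holds for all $m$.
\end{lemma}

\begin{proof}
Let $F$ be supported in (\ref{eq:block}). After splitting $F$ into $m$ pieces and relabeling, we may assume that its first wave number $q$ satisfies $|q|>\kappa/2$. Let $E=\{P\le|p|\le2P\}$. Its measure $|E|=\int_Edp$ is comparable to $P$. Define
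$$
g\big((\beta,p),(\gamma,q-p),\dots\big)=\delta_{\beta\gamma}\,\frac{i\,\one_E(p)}{2|E|\,V(p,q-p)}\sum_\alpha(\Gamma^{-1})_{\beta\alpha}\,F\big((\alpha,q),\dots\big).
$$
By (\ref{eq:sym2}), $|V(p,q-p)|\ge\kappa/4$ here if $\kappa_0$ is small. By (\ref{eq:merge}),
$$
Mg=F,\qquad\int|g|^2\lesssim\frac1{\kappa^2P}\int|F|^2 .
$$
On the support of $g$ we have $P\le|\bk|\le3P$. We also have $|\Omega|\lesssim\kappa$ there: the two new legs have the same type, so by (\ref{eq:sym1}) they contribute $O(|q|)$ to $\Omega$. Now (\ref{eq:rules}) gives
$$
\cN_m(X_F)\le\cN_m(X_{Mg}+\sA_0X_g)+\cN_{m+1}(\sA_0X_g).
$$
We use Lemma \ref{lem:trade} for the first term and $(\mathrm I_\theta)$ for the second. By (\ref{eq:P}),
$$
\cN_m(X_F)^2\lessapprox\Big(\kappa+P^{\vphi-\theta}+\frac{\kappa^2}{P^{\vphi+\theta}}\Big)\int|g|^2
\lesssim\frac{\kappa P^{-\theta}}{\kappa^2P}\int|F|^2=\kappa^{-\vphi-\theta'}\int|F|^2 .
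$$
We also have $\cN_m(X_F)^2\lesssim(\lambda+\kappa^2)^{-1}\int|F|^2$ by (\ref{eq:pm}). The smaller of these two bounds gives $(\mathrm I_{\theta'})$.
\end{proof}

\subsection{Upper bound on the symbol}\label{sec:upper}

\begin{lemma}\label{lem:II}
The estimate $(\mathrm{II}_{\theta'})$ holds for all $m$.
\end{lemma}

\begin{proof}
Let $h$ be supported in (\ref{eq:block}), and let $y$ be one of the terms (\ref{eq:split}). We may assume that the first leg of $h$ has type $\alpha$. Set $\zeta=\vphi-\theta'\in(1,\vphi)$. It suffices to show that
\begin{equation}\label{eq:goal}
\cN_m(X_y)^2\lessapprox\int(|\Omega|+\kappa^\zeta)|h|^2 .
\end{equation}
In this proof, $\Omega$ is the frequency of the configuration before splitting. After splitting it becomes
$$
\Omega'=\Omega-c_\alpha s(q)+c_\beta s(p)+c_\gamma s(q-p).
$$
Let $\delta$ be one third of the smallest gap between two velocities. By (B2), the term with $\alpha=\beta=\gamma$ vanishes. Two cases remain.

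\medskip\noindent{\bf Case 1: $\beta=\gamma\ne\alpha$.}
The part of $y$ where $|\Omega|\ge\delta|q|$ satisfies (\ref{eq:goal}) by (\ref{eq:bare}). We may thus assume that $|\Omega|<\delta|q|$ on the support of $y$.

For the part where $|p|>P$, we use $\cN_m\le\cN_{m+1}$ and $(\mathrm I_\theta)$:
$$
\cN_m(X_{y\one_{|p|>P}})^2\lessapprox\kappa^2P^{1-\vphi-\theta}\int|h|^2=\kappa^\zeta\int|h|^2 .
$$

For $|p|\le P$, (\ref{eq:sym2}) gives $\Omega'=\Omega+(c_\beta-c_\alpha)q+O(P^2|q|)$. Hence $\delta|q|\le|\Omega'|\lesssim\kappa$ if $\kappa_0$ is small. We set $g=iy\one_{|p|\le P}/\Omega'$. Then
$$
X_{y\one_{|p|\le P}}=\sA_0X_g,\qquad|g|\lesssim|h|\one_{|p|\le P},\qquad\sum_{\alpha'}\big|Mg((\alpha',q),\dots)\big|\lesssim\kappa P\,|h| .
$$
In particular $Mg$ is supported in the block (\ref{eq:block}). We write
\begin{equation}\label{eq:back}
\cN_m(\sA_0X_g)\le\cN_m(X_{Mg}+\sA_0X_g)+\cN_m(X_{Mg}).
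\end{equation}
We use Lemma \ref{lem:trade} for the first term. For the second we use $(\mathrm I_{\theta'})$, which was proved in Lemma \ref{lem:I}. By (\ref{eq:P}),
$$
\cN_m(\sA_0X_g)^2\lessapprox\Big((\kappa+P^{\vphi-\theta})P+\frac{\kappa^2P^2}{\kappa^{\vphi+\theta'}}\Big)\int|h|^2\lesssim\kappa^\zeta\int|h|^2 .
$$

\medskip\noindent{\bf Case 2: $\beta\ne\gamma$.}
By (B1) and (\ref{eq:sym2}), there is $p_0\in(0,1/2)$, depending only on $c$, such that $|\pa_p\Omega'|\ge\delta$ for $|p|,|q|\le p_0$. We take $\kappa_0\le p_0$. Since $\Omega'=O(\kappa)$ at $p=0$, we have for $|p|\le p_0$
\begin{equation}\label{eq:transversal}
|p|\lesssim\kappa+|\Omega'|,\qquad\int_{|p|\le p_0}\one_{|\Omega'|\le r}\,dp\lesssim r\quad\text{for }r\ge\lambda^2 .
\end{equation}
Let $\eta=\kappa^{3-\zeta}$, so that $\eta\ge\lambda^2$. We split $y=y_1+y_2+y_3$ according to the regions
$$
\{|p|>p_0\},\qquad\{|p|\le p_0,\ |\Omega'|\le\eta\},\qquad\{|p|\le p_0,\ |\Omega'|>\eta\}.
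$$

By (\ref{eq:pm}), $\|X_{y_1}\|_-^2\lesssim\kappa^2\int|h|^2$, which is admissible.

On the support of $y_2$ we have $|\bk|\ge\kappa/4$. Hence $(\mathrm I_\theta)$ and (\ref{eq:transversal}) give
$$
\cN_m(X_{y_2})^2\lessapprox\frac{\kappa^2\eta}{\kappa^{\vphi+\theta}}\int|h|^2=\kappa^{5-\zeta-\vphi-\theta}\int|h|^2 .
$$
This is at most $\kappa^\zeta\int|h|^2$, because
$$
5-2\zeta-\vphi-\theta=(5-3\vphi)+\theta\Big(\frac2\vphi-1\Big)>0 .
$$

Finally $X_{y_3}=\sA_0X_g$ with $g=iy_3/\Omega'$, and $|g|\lesssim\kappa|h|/|\Omega'|$. Summing (\ref{eq:transversal}) over dyadic values of $|\Omega'|$, we find
$$
\int|g|^2\lesssim\frac{\kappa^2}\eta\int|h|^2,\qquad\int|\Omega'||g|^2\lessapprox\kappa^2\int|h|^2,\qquad\int|Mg|^2\lessapprox\kappa^4\int|h|^2 .
$$
We use (\ref{eq:back}) again. Since $\vphi-\theta\ge1$, the weight in Lemma \ref{lem:trade} is $\lesssim\kappa+|\Omega'|$ on the support of $g$, by (\ref{eq:transversal}). The kernel $Mg$ is supported in (\ref{eq:block}), and we estimate it by (\ref{eq:pm}). Therefore
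$$
\cN_m(X_{y_3})^2\lessapprox\Big(\frac{\kappa^3}\eta+\kappa^2+\frac{\kappa^4}{\kappa^2}\Big)\int|h|^2\lesssim\kappa^\zeta\int|h|^2 .
$$
This proves (\ref{eq:goal}).
\end{proof}

Lemmas \ref{lem:I} and \ref{lem:II} complete the induction, and Proposition \ref{prop:main} is proved. For given $m$ and $j$, only the degrees up to $m+j$ are involved.

\subsection{Conclusion}

Fix $\theta=\vphi^{-j}\le\eps/4$. Take $K=k$ and $f=\hu_\alpha(k)\in\cH_1$. Then $\mu=\mu_f$ is a probability measure and $S_\alpha(k,t)=\int e^{-i\tau t}\mu(d\tau)$. We only use values $\lambda\in[|k|^{\vphi+\eps},|k|]$. For these, $L\ge|k|^{-5}\ge\lambda^{-2}$ and $|\log\lambda|\lesssim|\log|k||$.

Let $\omega_0=c_\alpha s(k)$. For $\omega=\omega_0$ we have $\sA_0f=\sA_-f=0$. We apply (\ref{eq:QN}) with $X=f$. Since $\|f\|_+^2=\lambda+D_{\alpha\alpha}\nu_0(k)$, the estimate $(\mathrm{II}_\theta)$ gives
$$
Q_f(\lambda,\omega_0)^{-1}-\lambda\lessapprox\lambda^{3/2}+|k|^{\vphi-\theta}.
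$$
As $\lambda Q_f\le1$, it follows that
\begin{equation}\label{eq:conc}
\int\frac{(\tau-\omega_0)^2}{\lambda^2+(\tau-\omega_0)^2}\,\mu(d\tau)=1-\lambda Q_f(\lambda,\omega_0)\lessapprox\lambda^{1/2}+\frac{|k|^{\vphi-\theta}}\lambda .
\end{equation}
For $\lambda=|k|^{\vphi-\eps}$, the left side of (\ref{eq:conc}) is thus at most $C|k|^{\eps/2}$. For $0\le t\le1/\lambda$ and real $x$, we have $|e^{-ixt}-1|^2\le Cx^2/(\lambda^2+x^2)$. Hence $|e^{i\omega_0t}S_\alpha(k,t)-1|\le C|k|^{\eps/4}$. Since $|\omega_0-c_\alpha k|\,t\le C|k|$, this proves (\ref{eq:before}).

Next, (\ref{eq:conc}) with $\lambda=|k|$ gives
$$
\mu\{|\tau|>c_*|k|\}\le\mu\{|\tau-\omega_0|>|k|\}\le C|k|^{1/4}.
$$
Now take $\lambda=|k|^{\vphi+\eps}$. For every $|\omega|\le c_*|k|$, (\ref{eq:QN}) and $(\mathrm I_\theta)$ give $\lambda Q_f(\lambda,\omega)\lessapprox|k|^{\eps-\theta}$. For $T\ge1/\lambda$ we conclude that
\begin{align*}
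\frac1T\int_0^T|S_\alpha(k,t)|^2dt&\le\frac eT\int_0^\infty e^{-t/T}|S_\alpha(k,t)|^2dt
=e\iint\frac{\mu(d\tau)\,\mu(d\omega)}{1+T^2(\tau-\omega)^2}\\
&\le e\int\lambda Q_f(\lambda,\omega)\,\mu(d\omega)\le C|k|^{\eps/2}+C|k|^{1/4}.
\end{align*}
This is (\ref{eq:after}). Theorem \ref{thm:1}, and with it Theorem \ref{thm:0}, is proved.\qed

\section{Proof of Theorem \ref{thm:2}}\label{sec:proof2}

We now take $K=\omega=0$ and $f=J_\alpha\in\cH_2$, whose kernel is $G_{\alpha\beta\gamma}v(p)$. We write $Q(\lambda)=Q_f(\lambda,0)$.

\begin{lemma}\label{lem:GK}
For every $\eta>0$ there is $\lambda_0>0$ such that, for $\lambda\le\lambda_0$ and $L\ge\lambda^{-2}$,
$$
\lambda^{1/\vphi-1+\eta}\le Q(\lambda)\le\lambda^{1/\vphi-1-\eta}.
$$
\end{lemma}

\begin{proof}
By (\ref{eq:QN}) and $(\mathrm I_\theta)$,
$$
Q(\lambda)\lessapprox\int\frac{dp}{\lambda+|p|^2+\min(1,|p|)^{\vphi+\theta}}\lesssim\lambda^{\frac1{\vphi+\theta}-1}.
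$$
For the lower bound, (B2) provides $\beta$ with $G_{\alpha\beta\beta}\ne0$. Let $\kappa=\lambda^{1/(\vphi-\theta)}$. Let $h$ be the indicator of the configurations $((\beta,p),(\beta,-p))$ with $|p|\le\kappa$. Then $\sA_0X_h=0$ because $s$ is odd, and $\sA_-X_h=0$ because $V(p,-p)=0$. Since $v\ge1/3$, the real number $\langle X_h,f\rangle$ has modulus at least $C^{-1}\kappa$. By (\ref{eq:pm}) and $(\mathrm{II}_\theta)$,
$$
\|X_h\|_+^2+\cN_2(\sA_+X_h)^2\lessapprox(\lambda+\kappa^{\vphi-\theta})\kappa=2\lambda\kappa .
$$
Hence (\ref{eq:QN}) gives $\lambda^{\frac1{\vphi-\theta}-1}=\kappa/\lambda\lessapprox Q(\lambda)$. It remains to take $\theta=\vphi^{-j}$ small.
\end{proof}

To return to real time, let $\sigma^2(t)$ be the variance in Theorem \ref{thm:2}, so that
$$
\sigma^2(t)=\int\frac{4\sin^2(\tau t/2)}{\tau^2}\,\mu_f(d\tau).
$$
Comparing the integrand with (\ref{eq:Q}), we get
\begin{equation}\label{eq:sigma}
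C^{-1}t^2\,\mu_f\{|\tau|\le1/t\}\le\sigma^2(t)\le Ct\,Q(1/t).
\end{equation}
Since $2-1/\vphi=3-\vphi$, the upper bound of the theorem follows from Lemma \ref{lem:GK}.

For the lower bound, we split (\ref{eq:Q}) at $|\tau|=1/t$. For any $\lambda>0$ this gives
$$
\lambda Q(\lambda)\le\mu_f\{|\tau|\le1/t\}+2\lambda^2t\,Q(1/t).
$$
Choose $\lambda=t^{-1-\delta}$ with $0<\delta\le1/2$, so that $L\ge t^3\ge\lambda^{-2}$. Apply Lemma \ref{lem:GK} with $\eta=\delta/10$. For large $t$ we obtain
$$
\mu_f\{|\tau|\le1/t\}\ge t^{-1/\vphi-\delta}-2t^{-1/\vphi-19\delta/10}\ge\tfrac12\,t^{-1/\vphi-\delta}.
$$
With (\ref{eq:sigma}) and $\delta<\eps$, this completes the proof.\qed

\section{Appendix}

\begin{lemma}\label{lem:app}
Assume (A1-A2). The process is globally defined, the standard Gaussian measure is invariant, and $\cA$ is skew-symmetric on polynomials. If $f,g$ are polynomials and $\psi=(\lambda-i\omega-\cL)^{-1}f$, then
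$$
\|\psi\|_+^2\le\Re\langle f,\psi\rangle,\qquad\langle(\sB+\sA)g,\psi\rangle=\langle g,f\rangle .
$$
\end{lemma}

\begin{proof}
Write $\cA=Z\cdot\nabla$ on the finite-dimensional state space. We first check that $u\cdot Z=0$. This is clear for the linear part. For the quadratic part on the lattice, the symmetry of $G$ gives
$$
(u_{x+1}-u_x)\cdot w_x=\tfrac13\big(G(u_{x+1},u_{x+1},u_{x+1})-G(u_x,u_x,u_x)\big),
$$
which sums to zero. In the Galerkin model the corresponding expression is the integral of $\frac13\pa_xG(u,u,u)$. Next, (\ref{eq:A}) gives
$$
\mathrm{div}\,Z=-i\sum_{\alpha,k}\Big(c_\alpha s(k)+2L^{-1/2}V(k,0)\sum_\gamma G_{\alpha\alpha\gamma}\hu_\gamma(0)\Big)=0,
$$
because $s$ and $V(\cdot,0)$ are odd. Hence $\cA$ is skew-symmetric for the Gaussian measure.

Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$, and let $Z_R=\chi(|u|/R)Z$. This field is bounded, divergence free and orthogonal to $u$. It has no component along the modes $k=0$, which are the only directions in which $\cL_0$ degenerates. Thus $Z_R\cdot\nabla$ is a skew-symmetric perturbation of $\cL_0$ with relative bound zero. The process with this drift preserves the Gaussian measure, and its resolvent $\psi_R$ lies in the domain of $\cL_0$. Consequently
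$$
\|\psi_R\|_+^2=\Re\langle f,\psi_R\rangle,\qquad\langle(\sB+Z_R\cdot\nabla+i\omega)g,\psi_R\rangle=\langle g,f\rangle .
$$
The field $Z_R$ does not appear in It\^o's formula for $|u|^2$. The probability of leaving the ball of radius $R$ before a fixed time therefore tends to zero as $R\to\infty$. Until this exit time, the truncated and the original process coincide. This proves global existence and invariance. Stationarity bounds all moments of $f$ along both processes, so $\psi_R\to\psi$ in $L^2$. We conclude by passing to the limit in the two identities, using the lower semicontinuity of $\|\cdot\|_+$ in the first.
\end{proof}

\end{document}
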